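\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nn}[1]{\|#1\|_{\cN}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tw}{tw}
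\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Excited bubbles and the spinorial Yamabe equation]{Excited bubbles and the spinorial Yamabe equation on non conformally flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spinorial Yamabe equation $D\psi=|\psi|^{2/(n-1)}\psi$ has a non-zero solution on every closed spin manifold of sufficiently large dimension which is not locally conformally flat. Nothing is assumed about the kernel of $D$, the Yamabe invariant or the B\"ar--Hijazi--Lott invariant. The solution comes from a strict Aubin inequality for a higher eigenvalue. For a range of indices $j$ we show that the conformal infimum of the $j$-th positive Dirac eigenvalue of the sphere is attained by a non-round metric, defined by an excited solution of the equation. Unlike a Killing spinor, this solution interacts with the Weyl tensor at first order.
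\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a closed connected Riemannian manifold $(M,g)$ of dimension $n$ with a spin structure $\sigma$. The \emph{spinorial Yamabe equation}
\begin{equation}\label{SY}
D\psi=|\psi|^{\frac2{n-1}}\psi
\end{equation}
is conformally covariant, and its exponent is critical. Away from the zeros of a solution, the metric $|\psi|^{4/(n-1)}g$ carries an eigenspinor of constant length. List the positive Dirac eigenvalues $\la_1^+\le\la_2^+\le\cdots$ with complex multiplicity, and put
$$\Lambda_j(M,[g],\sigma)=\inf_{\tilde g\in[g]}\la_j^+(\tilde g)\Vol(M,\tilde g)^{1/n}.$$
For $j=1$ this is the B\"ar--Hijazi--Lott invariant. The basic existence theorem reads as follows, with $\omega_n=\Vol(\Sn)$.

\begin{thm}[\cite{Am03,AGHM,Am09}]\label{old}
One has $\Lambda_1(M,[g],\sigma)\le\Lambda_1(\Sn)=\frac n2\,\omega_n^{1/n}$. If the inequality is strict, then \eqref{SY} has a non-zero solution.
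\end{thm}

Ammann, Humbert and Morel \cite{AHM} proved the strict inequality for conformally flat manifolds with invertible $D$ whose mass endomorphism has a positive eigenvalue; see \cite{ADHH} for manifolds that are flat near a point. This is the analogue of Schoen's half of the Yamabe problem. The analogue of Aubin's half \cite{Au}, where the Weyl tensor does not vanish, has remained open. The strict inequality was claimed for $n\ge6$ in \cite{SX}, but Wei and Xu \cite{WX} acknowledge a gap in that proof and show that a non-zero Weyl tensor can raise the energy of the standard test spinors. Solutions are also known for certain perturbations of the round metric \cite{IX,WX}, and for the equation with a linear term added \cite{Is}.

We settle the existence question for non conformally flat manifolds of large dimension.

\begin{thm}\label{main1}
There is an integer $n_0$ with the following property. If $n\ge n_0$ and $(M,g)$ is not locally conformally flat, then \eqref{SY} has a non-zero $C^1$ solution, with
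$$\int_M|\psi|^{\frac{2n}{n-1}}<e^2\Big(\frac n2\Big)^n\omega_n .$$
The same holds with $D$ replaced by $-D$.
\end{thm}

The proof does not decide whether $\Lambda_1(M,[g],\sigma)<\Lambda_1(\Sn)$. It uses a higher eigenvalue instead. Let $N=2^{[n/2]}$ be the rank of the spinor bundle.

\begin{thm}\label{main2}
For every sufficiently large integer $d$ there is $n_0(d)$ such that the following holds for $n\ge n_0(d)$.
\begin{enumerate}
\item For $dN+2^{n/4}<j\le(d+1)N$, the number $\Lambda_j(\Sn)$ does not depend on $j$ and is less than $e^{2/n}\Lambda_1(\Sn)$. It is attained by a smooth non-round metric invariant under $O(d)\times O(n+1-d)$.
\item If $(M,g)$ is not locally conformally flat and $dN+2^{n/4}<j\le dN+N/(4n^4)$, then
$$\Lambda_j(M,[g],\sigma)<\Lambda_j(\Sn).$$
\end{enumerate}
\end{thm}

We have not estimated $n_0$. The theorems say nothing about small dimensions or about conformally flat manifolds, and the solution may have zeros.

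The main obstacle to working above the first level is that solutions on $\Sn$ other than Killing spinors are not classified; see \cite{Xu} for what is known about their energies. We only need to control those of large Morse index. We show that they are almost round (Section~\ref{sec2}), and that none of index greater than $2dN+2^{n/4}$ has less energy than a certain symmetric solution, the \emph{excited bubble} (Sections~\ref{sec3} and~\ref{sec4}). The excited bubble comes with an $N$-dimensional eigenspace. The Weyl tensor splits this eigenspace at first order and pushes down at least $N/(4n^4)$ eigenvalues. This is far more than the $2^{n/4}$ dimensions lost in comparing a Morse index with a number of eigenvalues, so a min-max argument cannot lose all its energy to bubbles (Section~\ref{sec5}).

Several ideas are borrowed. Glaser, Grosse and Martin \cite{GGM} observed, for Schr\"odinger operators, that in high dimension one potential with many bound states can be cheaper than separate bubbles; see also \cite{FGL}. Higher conformal eigenvalues are studied in \cite{AH,HPP} for scalar operators and in \cite{KMP,Mar} for the Dirac operator on surfaces. Symmetric solutions on spheres go back to Ding \cite{Di}, and to Maalaoui \cite{Ma} for \eqref{SY}. Lower index bounds for min-max solutions go back to Bahri and Lions \cite{BL}. We also use Hijazi's conformal change \cite{Hi}, the classical passage from Sobolev to logarithmic Sobolev inequalities as $n\to\infty$, and the stability theorem of \cite{DEFFL}.

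\section{Solutions of large index on the sphere}\label{sec2}

Put $p=\frac{2n}{n-1}$, $q=\frac{2n}{n+1}$ and $2^*=\frac{2n}{n-2}$. We write $\ip\cdot\cdot$ for the real part of the Hermitian product, $(\cdot,\cdot)$ for its integral, and $\|\cdot\|$ for the $L^2$ norm. The Laplacian $\Delta$ is non-negative. On $\Sn$, integrals and the measure $|S|$ of a set refer to the invariant probability measure.

\subsection{Trivialization of the spinor bundle}

Let $\Sigma\oplus\Sigma'$ be a graded Clifford module for $\R^{n+1}$, with $\dim_{\mathbb C}\Sigma=N$, on which unit vectors act as Hermitian involutions. We write this action by juxtaposition. The Killing spinors with eigenvalue $n/2$ identify spinors on $\Sn$ with maps $\Sn\to\Sigma$ (see \cite{Ba}). At the point $x$,
$$X\cdot\psi=Xx\psi,\qquad\nabla_X\psi=\partial_X\psi-\tfrac12X\cdot\psi,\qquad D=\tfrac n2+\Gamma,\qquad\Gamma=\sum_ie_i\cdot\partial_{e_i}.$$
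Let $\cH_k$ be the space of real spherical harmonics of degree $k$. On $\cH_k\otimes\Sigma$ the eigenvalues of $\Gamma$ are $k$ and, if $k\ge1$, $-(k+n-1)$. Let $\cN$ be multiplication by $k$ on degree $k$. We write $\eta_k$, $\eta_{\le k}$, $\eta_{\ge k}$ for the components of $\eta$, and
$$\nn\eta^2=((1+\cN)\eta,\eta).$$
Let $E^\pm\subset H^{1/2}$ be the positive and negative spectral subspaces of $D$, with projections $\Pi_\pm$. Then $\Gamma=\cN$ on $E^+$.

We use three known inequalities:
\begin{gather}
(D^{-1}\phi,\phi)\le\tfrac2n\|\phi\|_q^2,\label{sharp}\\
\|\eta\|_p^2\le\|\eta\|^2+\tfrac2{n-1}(\cN\eta,\eta),\label{beck}\\
\|\eta_k\|_4\le3^{k/2}\|\eta_k\|.\label{hyper}
\end{gather}
The first is the variational form of $\Lambda_1(\Sn)=\frac n2\omega_n^{1/n}$, see \cite[Section 2]{AGHM}. The other two are in \cite{Be93} and \cite{Be92}. They extend to vector-valued functions by Minkowski's inequality.

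\subsection{Definition and first properties of the index}

Solutions of \eqref{SY} in $L^p$ are of class $C^{1,\alpha}$ \cite{Is}. To a solution $\psi$ on $M$ we attach $V=|\psi|^{2/(n-1)}$, $\hat\psi=\psi/|\psi|$ and the linearization
$$A\xi=V\big(\xi+\tfrac2{n-1}\ip\xi{\hat\psi}\hat\psi\big).$$

\begin{defn}
The \emph{energy} of $\psi$ is $\cE(\psi)=(\frac n2)^{-n}\omega_n^{-1}\int_MV^n\,dv_g$. Its \emph{index} $\nu(\psi)$ is the number of eigenvalues $\ge1$, with real multiplicity, of the compact operator $K_A=A^{1/2}D^{-1}A^{1/2}$. Here $D^{-1}$ is taken to be zero on $\ker D$.
\end{defn}

On $\Sn$ both numbers are conformally invariant, and we put
$$\rho=(2V/n)^n,\qquad U=2V-n-2,\qquad\text{so that}\qquad\cE=\int\rho,\qquad\rho=\Big(1+\frac{U+2}n\Big)^n.$$
By \eqref{sharp}, $\cE\ge1$ if $\psi\ne0$, and $\|K_A\|\le(1+\frac2{n-1})\cE^{1/n}$. So if $\cE\le e^2$, there are $\nu=\nu(\psi)$ spinors $\xi_a$ with
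\begin{equation}\label{eig}
D\xi_a=\la_aA\xi_a,\qquad(A\xi_a,\xi_b)=\delta_{ab},\qquad1-C/n\le\la_a\le1.
\end{equation}
Let $L$ be their real span. Then $L\cap E^-=0$ and
\begin{equation}\label{neg}
(D\chi,\chi)\le(A\chi,\chi)\qquad\text{for }\chi\in L+E^-.
\end{equation}
Indeed, for $\xi\in L$ we have $D\xi=A\xi'$ with $(A\xi',\xi')\le(D\xi,\xi)$. If $\chi-\xi\in E^-$, then $(D\chi,\chi)\le2(D\xi,\chi)-(D\xi,\xi)\le(A\chi,\chi)$.

\subsection{Solutions of large index are almost round}

\begin{prop}\label{round}
Let $\psi$ run through a sequence of solutions on spheres with $n\to\infty$, $\cE\le e^2$ and $\nu/N\to\infty$. Then, after conformal transformations, $\|\rho-e^2\|_1\to0$.
\end{prop}

For the proof, call $(u,\phi)$ a \emph{pair} if $u>0$ is a $C^1$ function such that $\mu=u^{2^*}$ has integral one, and $\phi:\Sn\to\operatorname{Hom}_\R(\R^J,\Sigma)$ is a $C^1$ map of Hilbert--Schmidt norm $|\phi|\equiv1$, for some $J$. We regard $\phi$ as a $J$-tuple of spinors for the metric $u^{4/(n-2)}g_{\Sn}$, with Dirac operator $\tilde D$. Let $\pr$ be the projection onto the kernel of Clifford multiplication, and let $\cS(u)=\int u^2+\frac4{n(n-2)}|\nabla u|^2$. Define
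\begin{align*}
\df&=\tfrac n2(\cS(u)-1),\qquad\tw=\tfrac2{n-1}\int\big|\pr\big(u\,d\phi-\tfrac1{n-2}du\otimes\phi\big)\big|^2,\\
\cF&=\df+\tw-2\int|\phi|_{\rm op}^2\,\mu,\qquad\alpha=\sup_\Pi\int|\phi\Pi|^2\mu,\\
\beta&=\frac1{n^2}\int\big|\tilde D\phi-\tfrac n2\phi\big|^2\mu=\frac1{n^2}\int\big|u\Gamma\phi+\tfrac{n-1}{n-2}\nabla u\cdot\phi+\tfrac n2(u-\mu^{1/2})\phi\big|^2,
\end{align*}
where $\Pi$ runs over the orthogonal projections of $\R^J$ of rank at most $2N$. The Sobolev inequality gives $\df\ge0$. The integral in $\tw$ is the squared norm of the twistor operator of the new metric applied to $\phi$. Hence all five quantities are M\"obius invariant, and the Schr\"odinger--Lichnerowicz formula gives, as in \cite{Hi},
\begin{equation}\label{SL}
\frac4{n^2}\int|\tilde D\phi|^2\mu=1+\frac2n(\df+\tw).
\end{equation}
A sequence of pairs is \emph{admissible} if $n\to\infty$ and $\alpha+\beta\to0$.

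\begin{lem}\label{pairs}
Every admissible sequence satisfies $\liminf\cF\ge2$. If $\cF\to2$, then $\df\to0$.
\end{lem}

\begin{proof}
Let $m_*\ge-2$ be the infimum of $\liminf\cF$ over all admissible sequences. We may assume $m_*\le2$. By a diagonal argument there are admissible sequences with $\cF\to m_*$. Take any such sequence; $\df$ and $\tw$ are bounded along it. It suffices to prove $\cF\ge\df+2-o(1)$.

\step{Step 1. A Poincar\'e inequality.} We claim that, uniformly over $C^1$ maps $F$ into Euclidean spaces with $|F|\le1$,
\begin{equation}\label{poinc}
\frac1n\int u^2|\nabla F|^2\ge\Var_\mu F-o(1).
\end{equation}
First let $f$ be a sequence of real functions with $|f|\le K$. We may assume $\int f\mu=0$ and $\int u^2|\nabla f|^2\le K^2n$. For small fixed $t$ put $u_\pm=u\sqrt{1\pm tf}$ and $Z_\pm=\|u_\pm\|_{2^*}^2$. Then
\begin{align*}
Z_\pm&=1+\frac2n\int(1\pm tf)\log(1\pm tf)\,\mu+O(n^{-2}),\\
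\tfrac12\big(\cS(u_+)+\cS(u_-)\big)&=\cS(u)+\frac{t^2}{n(n-2)}\int\frac{u^2|\nabla f|^2}{1-t^2f^2}.
\end{align*}
The formulas for $\alpha$ and $\beta$ show that the two sequences $(Z_\pm^{-1/2}u_\pm,\phi)$ are admissible. The averages of their values of $\tw$ and of $\int|\phi|_{\rm op}^2\mu$ differ from the original ones by $O(1/n)$. Since $\cS(u_\pm)\ge Z_\pm$, both $\cS(u_\pm)$ are $1+O(1/n)$. So the average of their values of $\cF$ is at most
$$\cF(u,\phi)+\frac{t^2}{2n}\int\frac{u^2|\nabla f|^2}{1-t^2f^2}-\frac{t^2}2\int f^2\mu+o(1).$$
This average is at least $m_*-o(1)$. Letting $t\to0$ proves \eqref{poinc} for real functions, uniformly for each bound $K$. For vector-valued $F$, apply this to a smooth $1$-Lipschitz truncation of $\ip GF$ at height $K$, where $G$ is a standard Gaussian vector. Take the expectation and let $K\to\infty$.

\step{Step 2. Centering.} After a M\"obius transformation we may assume $\int x\,\mu=0$. Then \eqref{poinc} with $F=x$ gives $\int u^2\ge1-o(1)$. Hence $\int|\nabla u|^2=o(n^2)$. Since $u^2-\mu\le C/n$ pointwise, also $\|u^2-\mu\|_1\to0$. Now $\beta\to0$ gives $\int u^2|\Gamma\phi|^2=o(n^2)$. As $|\pr d\phi|^2=|d\phi|^2-\frac1n|\Gamma\phi|^2$, we obtain
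$$\tw=\frac2n\int u^2|d\phi|^2+o(1).$$
The matrix $\int\phi\,\mu$ has rank at most $2N$, so $|\int\phi\,\mu|^2\le\alpha\to0$. By \eqref{poinc}, $\tw\ge2-o(1)$.

\step{Step 3. The last term of $\cF$.} Put $\Phi=u\phi$. Since $\int|d\Phi|^2=o(n^2)$, there is $k=o(n)$ with $\|\Phi-\Phi_{\le k}\|\to0$. Let $\Pi$ project onto the top $2N$ eigendirections of the matrix $\int\Phi^*\Phi$, whose trace is at most $1$. Then $\|\Phi\Pi\|\to0$, and the remaining eigenvalues are at most $1/(2N)$. By the addition theorem for spherical harmonics,
$$|\Phi_{\le k}(x)(1-\Pi)|_{\rm op}^2\le\frac{\dim\cH_{\le k}}{2N}=\frac{e^{o(n)}}{2N}\to0.$$
Therefore $\int|\phi|_{\rm op}^2\mu\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{round}]
Let $\Xi=(\xi_1,\dots,\xi_\nu)$ be given by \eqref{eig}, scaled so that $\int|\Xi|^p=1$. Put $u=|\Xi|^{(n-2)/(n-1)}$, $\phi=\Xi/|\Xi|$ and $t=\rho/\mu$. (If $\Xi$ has zeros, append a constant spinor of length $\ep$. Since $\ep^2|\Xi|^{-2/(n-1)}\le\ep^{2-2/(n-1)}$, the resulting errors below tend to zero with $\ep$ for each $n$.) The columns of $\tilde D\phi$ are
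$$\tfrac n2\,t^{1/n}\la_a\big(\phi_a+\tfrac2{n-1}\ip{\phi_a}{\hat\psi}\hat\psi\big).$$
So \eqref{SL} gives
\begin{equation}\label{SL2}
1+\frac2n(\df+\tw)\le\int t^{2/n}\Big(1+\frac{4n}{(n-1)^2}|\phi|_{\rm op}^2\Big)\mu.
\end{equation}
Since $t^{2/n}-1\le\frac2nt$ and $\int t\mu\le e^2$, it follows that
$$\int(t^{1/n}-1)^2\mu\le\int|t^{2/n}-1|\,\mu\le C/n.$$
Thus $\beta\to0$. The orthogonality in \eqref{eig} gives $\int t^{1/n}\phi^*\phi\,\mu\le C/\nu$, so $\alpha\le CN/\nu+o(1)\to0$. The sequence is therefore admissible, and \eqref{SL2} gives
$$\cF\le\frac n2\int(t^{2/n}-1)\mu+o(1)\le2+2\int\big(\sqrt{t/e^2}-1\big)\mu+o(1).$$
The last integral is non-positive. By Lemma~\ref{pairs} it tends to zero, which means $\|\rho-e^2\mu\|_1\to0$, and moreover $\df\to0$.

The stability theorem of \cite{DEFFL} states that $\cS(u)-\|u\|_{2^*}^2\ge\frac cn\inf\cS(u-v)$, with an absolute constant $c>0$, where $v$ runs over the M\"obius images of constants. So after a M\"obius transformation $\|u-1\|\to0$. As in Step 2, $\|\mu-1\|_1\to0$.
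\end{proof}

\subsection{Integrability}

Let $\psi$ be a solution on $\Sn$ and let $u=\rho^{1/2^*}$. On $\{\psi\neq0\}$, the metric $V^2g_{\Sn}$ has a unit eigenspinor $\phi$ with eigenvalue $1$. Its scalar curvature is therefore $4(1-|\nabla\phi|^2)\le4(n-1)/n$. This says that
\begin{equation}\label{subsol}
\frac4{n(n-2)}\Delta u+u\le u^{\frac{n+2}{n-2}}\qquad\text{where }\psi\ne0.
\end{equation}

\begin{lem}\label{moser}
There are absolute constants $\ep_0>0$ and $C_k$ such that $n\ge10$ and $\|\rho-e^2\|_1\le\ep_0$ imply $\int\rho^k\le C_k$ for all $k\geq1$.
\end{lem}

\begin{proof}
Let $K>1$, $S=\{\rho>K\}$ and $m(k)=\int_S\rho^k$. Put $k'=k^2/(2k-1)\le k$, $v=u^k$, $v_K=K^{k/2^*}$, $z=(v-v_K)_+$ and $W=\frac n2(\rho^{2/n}-1)$. Test \eqref{subsol} with $(u^{2k-1}-K^{(2k-1)/2^*})_+$ and use $v^2\le z^2+2v_Kv$. This gives
$$\|z\|_{2^*}^2\le\cS(z)\le\int_S\Big(1+\frac{2k'}nW\Big)z^2+\frac{4k'v_K}n\int_SWv.$$
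By the inequalities of Bernoulli and H\"older, the first integral is at most $m(k')^{2/n}\|z\|_{2^*}^2$. On $S$ we have $Wv\le4\rho^{3k/4}$. So if $m(k')\le1/e$, then
$$\|z\|_{2^*}^2\le16k'v_K|S|^{1/4}m(k)^{3/4}.$$
Since $m(k)\le C(k,K)(\|z\|_{2^*}^{2^*}+|S|)$, Young's inequality gives $m(k)\le C(k,K)|S|$.

Take $K=e^3$. Then $|S|+m(1)\le C\ep_0$. For small $\ep_0$, continuity in $k$ shows that $m(k)<1/e$ for $1\le k\le2$. Finally, suppose that $\int\rho^k\le C_k$ for some $k\ge2$. Since $(k+1)'<k$, we get $m((k+1)')\le1/e$ for a $K$ depending only on $k$. This bounds $\int\rho^{k+1}$.
\end{proof}

From now on $d$ is a large integer and $n$ is large compared with $d$. We write $o(1)$ for a quantity that tends to zero as $n\to\infty$ with $d$ fixed. We write $\ep_d$ for a non-negative quantity with $\lim_{d\to\infty}\limsup_{n\to\infty}\ep_d=0$. Constants $c,C$ are absolute, and $c_d,C_d$ depend on $d$ only.

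Call a solution \emph{centered} if it maximizes $\int\sqrt\rho$, or equivalently minimizes $\|\sqrt\rho-e\|$, in its conformal orbit. The maximum exists because the integral tends to zero at infinity of the M\"obius group. At a maximum,
\begin{equation}\label{center}
\int\sqrt\rho\;x=0.
\end{equation}
Proposition~\ref{round}, Lemma~\ref{moser} and interpolation give the following.

\begin{cor}\label{cround}
A centered solution with $\cE\le e^2$ and $\nu\ge dN/4$ satisfies $\int\rho^k\le C_k$ and $\|\rho-e^2\|_k\le\ep_d$ for each fixed $k$.
\end{cor}

\begin{lem}\label{small}
Let $\rho,\rho'$ satisfy the bounds of Lemma~\ref{moser}, and let $0\le F\le C(1+U_++U'_+)$. For every $\ep>0$ there is $\tau>0$, independent of $n$, such that $|\{F>\tau\}|\le\tau$ implies $\int F|\eta|^2\le\ep\nn\eta^2$ for all $\eta$.
\end{lem}

\begin{proof}
We have $(1+U_+/n)^n\le\max(1,\rho)$, and likewise for $U'$. So, given $a$, we get $\int(1+aF/n)^n\le2$ for small $\tau$. H\"older's inequality and \eqref{beck} give
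$$\int\Big(1+\frac{aF}n\Big)|\eta|^2\le\Big(1+\frac1n\Big)\Big(\|\eta\|^2+\frac2{n-1}(\cN\eta,\eta)\Big).$$
Hence $\int F|\eta|^2\le\frac3a\nn\eta^2$.
\end{proof}

In particular, under the conclusions of Corollary~\ref{cround},
\begin{equation}\label{Usmall}
\int U_+|\eta|^2\le\ep_d\nn\eta^2.
\end{equation}

\section{The excited bubble}\label{sec3}

\subsection{Definition}

Split $\R^{n+1}=P\oplus Q$ orthogonally, with $\dim P=d$ and $\dim Q=m=n+1-d$. Write $x=x_P+x_Q=\sin\theta\,y+\cos\theta\,z$ with unit vectors $y\in P$ and $z\in Q$. Put $I=zy$, a skew-Hermitian operator with $I^2=-1$. Let $\phi$ be a $\Sigma$-valued function of $y$ with $\Gamma_P\phi=\kappa\phi$, where $\Gamma_P$ is the operator $\Gamma$ of the unit sphere of $P$. Since $\Gamma_P(y\phi)=-(\kappa+d-1)y\phi$, a computation gives, for functions $a,b$ of $\theta$,
\begin{equation}\label{sep}
\begin{split}
\Gamma\big((a+bI)\phi\big)={}&\big[b'+\kappa a+\big((\kappa+d-1)\cot\theta-(m-1)\tan\theta\big)b\big]\phi\\
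&+\big[-a'+\kappa\cot\theta\,a-(\kappa+n-1)b\big]I\phi.
\end{split}
\end{equation}

Fix a unit vector $\psi_0\in\Sigma'$ and take $\phi=y\psi_0$, for which $\kappa=1-d$. The spinors $(ay+bz)\psi_0$ with real $a,b$ form a class which is preserved by $D$, by $D^{-1}$ and by multiplication with functions of $\theta$. Their lengths are invariant under $O(d)\times O(m)$, and all orbits of this group have positive dimension. By the improved Sobolev embedding for invariant functions \cite{HV}, $W^{1,q}$ embeds compactly in $L^p$ on this class. So $\|D\psi\|_q^2/(D\psi,\psi)$ attains its infimum over the spinors in the class with positive denominator, and a multiple of the minimizer solves \eqref{SY}.

\begin{defn}
This solution is the \emph{excited bubble}. We write $V_*,U_*,\rho_*,\cE_*$ for the quantities attached to it. We let $\psi_*=X_*\psi_0$, with $X_*=ay+bz$, be its positive multiple for which
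$$r:=a^2+b^2=\rho_*^{(n-1)/n}.$$
\end{defn}

With $w=V_*-n/2$, the equation $D\psi_*=V_*\psi_*$ reads
\begin{equation}\label{ode}
b'-(m-1)\tan\theta\,b=(w+d-1)a,\qquad a'+(d-1)\cot\theta\,a=-(w+m-1)b,
\end{equation}
with $a(0)=b(\pi/2)=0$. By Gronwall's lemma, applied to the integrated equations at the end points, $r$ has no zero. So $V_*$ is smooth and positive. The system does not involve $\psi_0$. Hence
$$B=\{X_*\psi_0:\psi_0\in\Sigma'\}$$
is a space of complex dimension $N$ on which $D=V_*$.

The spinor $(mx_P-dx_Q)\psi_0$ is in the class and has eigenvalue $n/2+1$. Its normalized squared length is $\varrho=(m^2\sin^2\theta+d^2\cos^2\theta)/(md)$. Therefore $\cE_*\le(1+2/n)^n(\int\varrho^{n/(n+1)})^{n+1}$. As $n\to\infty$, $\varrho$ converges in law, with all moments, to $\chi^2_d/d$. So the last factor tends to $e^{-H}$, where $H=\mathbb E[\varrho\log\varrho]$ for the limit law. This $H$ is the value of the digamma function at $d/2+1$, minus $\log(d/2)$. Hence $H\ge\log(1+1/d)$, and
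\begin{equation}\label{Estar}
\limsup_{n\to\infty}\cE_*\le e^{2-1/(2d)}.
\end{equation}

\subsection{The limit profile}

Define $s\ge0$ by $\sinh(s/\sqrt n)=\tan\theta$. As $n\to\infty$, the law of $s$ tends to the law $\gamma$ of the length of a standard Gaussian vector in $\R^d$. Integrals of $\Phi$ below are taken with respect to $\gamma$. Every assertion that we make for large $n$ can be proved by contradiction, so we pass freely to subsequences.

\begin{lem}\label{limit}
Along a subsequence, $a\to\Phi$ and $\sqrt n\,b\to-(\Phi'+\frac{d-1}s\Phi)$, locally uniformly in $s>0$. The function $\Phi$ has isolated zeros and solves
\begin{equation}\label{lode}
-\Phi''-\Big(\frac{d-1}s-s\Big)\Phi'+\frac{d-1}{s^2}\Phi=\Phi\log|\Phi|.
\end{equation}
For $|k|\le2$, the integrals of $s^k\rho_*$, $s^kw^2r$ and $s^knb^2$, written as integrals in $s$, have a common integrable majorant. Moreover $\cE_\infty:=\int\Phi^2=\lim\cE_*\ge1$ and
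\begin{equation}\label{hardy}
\int s^{-2}\Phi^2\le\frac{\cE_\infty}d,\qquad\int s^2\Phi^2>d\,\cE_\infty.
\end{equation}
\end{lem}

\begin{proof}
The metric $\cos^{-2}\theta\,g_{\Sn}$ is that of $\mathbb H^d\times\mathbb S^{m-1}$, with scalar curvature $(n-1)(n-2d)$. Put $v=(\rho_*\cos^n\theta)^{1/2^*}$. Regard $v$ as a function on the hyperbolic space of curvature $-1/n$, where $s$ is the distance to the origin. By conformal covariance, \eqref{subsol} becomes
$$\Delta v\le\frac{n-2}{4n}\Big(n\big(v^{4/(n-2)}-1\big)+2d\Big)v,\qquad\int v^{2^*}\le C_d.$$
For large $n$ the coefficient of $v$ is at most $C_d(1+v^{1/d})$, which is subcritical in dimension $d$. The local maximum principle gives $\sup_{B_{1/2}}v\le C_d\|v\|_{L^2(B_1)}$ on all unit balls. As $v$ is radial, $v\to0$ for $s\to\infty$, uniformly in $n$. Hence $\Delta v\le-16v$ for $s\ge C_d$, and comparison with $e^{-4s}$ gives $v\le C_de^{-4s}$.

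Now $\cos^{(n-1)/2}\theta\,\sqrt r=v^{(n-1)/(n-2)}$ and $V_*=\frac n2v^{2/(n-2)}\cosh(s/\sqrt n)$. So $|w|\le C_d(1+|\log v|+s^2)e^{s/\sqrt n}$, and
$$\cos^{(n-1)/2}\theta\,(1+|w|)\sqrt r\le C_de^{-3s}.$$
The first equation in \eqref{ode} integrates to $\cos^{m-1}\theta\;b=-\int_\theta^{\pi/2}\cos^{m-1}(w+d-1)a$. Since $d\theta\le ds/\sqrt n$, this gives $\cos^{(n-1)/2}\theta\,\sqrt n\,|b|\le C_de^{-3s}$. The probability measure multiplied by $\cos^{-n}\theta$ is at most $C_d\,s^{d-1}e^{(d-1)s/\sqrt n}ds$. This proves the domination.

By \eqref{ode} and the Arzel\`a--Ascoli theorem, $(a,\sqrt n\,b)$ has a locally uniform limit $(\Phi,\Psi)$. We have $w\to\log|\Phi|$ where $\Phi\neq0$, and
$$\Psi'-s\Psi=(\log|\Phi|+d-1)\Phi,\qquad\Phi'+\tfrac{d-1}s\Phi=-\Psi.$$
This is \eqref{lode}. The function $\Psi$ is bounded near $0$, so $\Phi=O(s)$. The nonlinearity satisfies Osgood's uniqueness condition, so the zeros of $\Phi$ are simple.

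The map $\varphi=\Phi e^{-s^2/4}y$ on $\R^d$ decays exponentially, together with its gradient, and solves $\Delta\varphi=(\log|\varphi|+d/2)\varphi$. Multiplying by $\varphi$ and by $s\,\partial_s\varphi$ gives $\int|\nabla\varphi|^2=\frac d4\int|\varphi|^2$. Hardy's inequality gives
$$\int|\nabla\varphi|^2\ge\Big(\frac{(d-2)^2}4+d-1\Big)\int\frac{|\varphi|^2}{s^2}=\frac{d^2}4\int\frac{|\varphi|^2}{s^2}.$$
This is the first inequality in \eqref{hardy}. The second follows by Cauchy--Schwarz.
\end{proof}

We record that \eqref{lode} implies
\begin{equation}\label{nehari}
\int\Phi'^2+(d-1)\int s^{-2}\Phi^2=\int\Phi^2\log|\Phi|.
\end{equation}

\subsection{The eigenvalues below the bubble}

\begin{lem}\label{below}
There are spaces $Z_0,Z_1$ of $H^1$ spinors, of complex dimensions $N$ and $(d-1)N$, which are orthogonal both in $L^2$ and for the form $D-V_*$. For $\xi_0\in Z_0$ and $\xi_1\in Z_1$,
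\begin{align*}
((D-V_*)\xi_0,\xi_0)&\le-c_d\|\xi_0\|^2,&\|(D-V_*)\xi_0\|^2&\le C_d\|\xi_0\|^2,\\
((D-V_*)\xi_1,\xi_1)&\le-\frac{c_d}n\|\xi_1\|^2,&\|(D-V_*)\xi_1\|^2&\le\frac{C_d}n\|\xi_1\|^2.
\end{align*}
Every $\xi\in Z=Z_0\oplus Z_1$ satisfies $|\xi|^2\le C_d\,r\,(1+n^{-2}\cot^2\theta)\|\xi\|^2$.
\end{lem}

\begin{proof}
By \eqref{nehari} there is a smooth function $h(s)$, compactly supported in $\{s>0,\ \Phi\ne0\}$, with $\int(h'^2-h^2\log|\Phi|)\,d\gamma<0$. Let $Z_0$ consist of the spinors $(h-\frac1n\partial_\theta h\,I)\phi$ with constant $\phi\in\Sigma$. By \eqref{sep} with $\kappa=0$, the coefficient of $I\phi$ in $(D-V_*)\xi_0$ tends to zero. The coefficient of $\phi$ tends uniformly to $-h''-(\frac{d-1}s-s)h'-h\log|\Phi|$. This gives the first line.

Let $Z_1$ consist of the spinors $(a+b_1I)\phi$, where $b_1=b+\frac dm\cot\theta\,a$, and $\phi$ is linear in $y$ with $\Gamma_P\phi=\phi$. These $\phi$ form a space of dimension $(d-1)N$. From \eqref{sep} with $\kappa=1$ and \eqref{ode},
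$$(D-V_*)\xi_1=-\frac dm(w-1)\cot\theta\;b\,\phi-\Big(d\,b_1+\frac dm(w-1)\cot\theta\;a\Big)I\phi.$$
Since $\cot\theta\le\sqrt n/s$, Lemma~\ref{limit} bounds the norm of this spinor as claimed. Normalize $\phi$ to have mean square one. Then
$$((D-V_*)\xi_1,\xi_1)=-d\int b_1^2-\frac dm\int(w-1)\cot\theta\;a\,(b+b_1).$$
Put $\ell=\log|\Phi|-1$. As $\sqrt n\,b_1\to-(\Phi'-\Phi/s)$, the product of this expression with $n/d$ tends to
$$-\int\Big(\Phi'-\frac\Phi s\Big)^2+\int\ell\,\Big(\frac{(\Phi^2)'}s+\frac{d-2}{s^2}\Phi^2\Big).$$
Integration by parts gives $\int(\Phi^2)'/s=\int\Phi^2(1-\frac{d-2}{s^2})$. With \eqref{nehari}, this shows that the first integral above equals $\int\ell\Phi^2$. Another integration by parts shows that the second equals $\int\ell\Phi^2-\frac12\int(\Phi^2)'/s$. So the limit is
$$-\frac12\int\Phi^2\Big(1-\frac{d-2}{s^2}\Big)\le-\frac{\cE_\infty}d,$$
by \eqref{hardy}. This gives the second line.

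The two spaces, and their images under $D-V_*$, lie in the eigenspaces of $\Gamma_P$ for $\{0,1-d\}$ and $\{1,-d\}$ respectively. This gives the orthogonality. The pointwise bound follows from the definitions.
\end{proof}

\begin{cor}\label{inertia}
Let $V\ge0$ be a bounded function with $\|(V-V_*)\xi\|\le C_d\,n^{-2}\|\xi\|$ for $\xi\in Z$. Then $D-V$ is negative definite on $Z\oplus E^-$.
\end{cor}

\begin{proof}
On $E^-$ we have $D-V\le-n/2$. So for $\xi\in Z$ and $\zeta\in E^-$, the value of the form at $\xi+\zeta$ is at most $((D-V)\xi,\xi)+\frac4n\|(D-V)\xi\|^2-\frac n4\|\zeta\|^2$. Now apply Lemma~\ref{below}.
\end{proof}

Taking $V=V_*$ and using the min-max principle, we see that
\begin{equation}\label{count}
D\xi=\la V_*\xi\quad\text{has at least $dN$ eigenvalues in $(0,1)$.}
\end{equation}
Since $A\ge V_*$, the excited bubble has index at least $2dN$.

\begin{lem}\label{starround}
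The density $\rho_*$ satisfies \eqref{center} and the conclusions of Corollary~\ref{cround}. Let $\varsigma=\operatorname{sign}\Phi(s)$. After changing the sign of $X_*$ if necessary,
$$\hat\psi_*-\varsigma\,y\psi_0\to0\ \text{ in measure},\qquad\big\|\varsigma-\sqrt{n/d}\,\sin\theta\big\|_4\le\ep_d.$$
\end{lem}

\begin{proof}
The function $\rho_*$ is even, so \eqref{center} holds. By Proposition~\ref{round}, $\|\rho_*-e^2J\|_1\le\ep_d$ for the Jacobian $J=(\cosh t+\sinh t\,\ip xv)^{-n}$ of some M\"obius transformation, $|v|=1$. Hence $\|J(x)-J(-x)\|_1\le\ep_d$. Since $J(x)J(-x)\le1$, this gives $\|(J-1)_+\|_1\le\ep_d$, and so $\|\rho_*-e^2\|_1\le\ep_d$. Now apply Lemma~\ref{moser}.

It follows that $\Phi^2-e^2$ has norm at most $\ep_d$ in $L^2(\gamma)$. So does $(d-1)s^{-2}-1$. By \eqref{nehari}, $\int\Phi'^2\le\ep_d$. The Gaussian Poincar\'e inequality shows that $\Phi$ is $\ep_d$-close to $e$ or to $-e$. The remaining assertions follow from this and Lemma~\ref{limit}.
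\end{proof}

\subsection{The Weyl form}

Project stereographically from a unit vector $e_0\in Q$. The spinor $X_*\psi_0$ becomes a spinor $\varphi$ on $\R^n$, with coordinates $\mathrm x$, such that $|\varphi|=O(|\mathrm x|^{1-n})$ and $|\nabla\varphi|=O(|\mathrm x|^{-n})$. Define a symmetric tensor by
$$T(X,X)=\ip{X\cdot\nabla_X\varphi}\varphi-\tfrac1n\ip{D\varphi}\varphi|X|^2.$$
It is trace-free. It is divergence-free because it is the energy-momentum tensor of a multiple of a solution of \eqref{SY}. For unit vectors $X$, the density $T(X,X)\,dv$ is conformally invariant. For an algebraic curvature tensor $R$, define a Hermitian form on $\Sigma'$ by
$$\cW_R(\psi_0)=\int_{\R^n}h_{ij}T_{ij},\qquad h_{ij}=-\tfrac16R_{iklj}\mathrm x^k\mathrm x^l.$$

\begin{prop}\label{weyl}
For every Weyl tensor $W\ne0$ there is $R$ in the $SO(n)$-orbit of $W$ such that $\cW_R$ is negative definite on a complex subspace of dimension at least $N/(4n^4)$.
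\end{prop}

\begin{proof}
If $R$ has no Weyl part, then $h$ is the sum of a multiple of the metric and a Lie derivative of the metric along a cubic vector field. In that case $\cW_R=0$. So $\cW_R$ depends only on the Weyl part of $R$.

Take $R=(d\mathrm x^1\wedge d\mathrm x^2)^{\otimes2}$, with both coordinates in $P$. Then $h$ is a non-zero multiple of $X\otimes X$, where $X$ is a rotation field tangent to the spheres $\{y\text{ varies}\}$. For a unit vector $v$ tangent to these spheres in $\Sn$, we have $\partial_v\psi_*=\frac a{\sin\theta}v\psi_0$, and hence
$$T(v,v)=-a^2-\cot\theta\;ab-\frac wn\,r,$$
for every unit $\psi_0$. So $\cW_R(\psi_0)$ is a non-zero multiple of
$$n\int_{\Sn}T(v,v)\,\frac{\sin^2\theta}{(1-\ip x{e_0})^2}.$$
The average of $(1-\ip x{e_0})^{-2}$ over $z$ tends to $1$ uniformly in $\theta$. By Lemma~\ref{limit}, the last display tends to
$$\int\big(-s^2\Phi^2+s\Phi\Phi'+(d-1)\Phi^2\big)=-\frac12\int(s^2-d)\Phi^2-\cE_\infty,$$
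which is negative by \eqref{hardy}.

Thus $R\mapsto\operatorname{tr}\cW_R$ is a non-zero linear form on Weyl tensors. These form an irreducible representation of $SO(n)$. So the linear form does not vanish identically on the orbit of $W$, and it has mean zero there. Choose $R$ in the orbit with $\operatorname{tr}\cW_R<0$.

The group $\mathcal K=\operatorname{Spin}(d)\times\operatorname{Spin}(n-d)$ preserves $X_*$, so $\cW_{kR}$ is conjugate to $\cW_R$ for $k\in\mathcal K$. The average of these forms has a negative eigenvalue. Its eigenspace is a $\mathcal K$-submodule of $\Sigma'$, hence has dimension at least $N/4$. By Carath\'eodory's theorem, the average is a convex combination of at most $n^4$ of the forms $\cW_{kR}$. If each of them were non-negative on a subspace of codimension less than $N/(4n^4)$, the average would be non-negative on a subspace of codimension less than $N/4$. This is impossible.
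\end{proof}

\section{The estimates}\label{sec4}

\subsection{The lower bound on the sphere}

\begin{thm}\label{threshold}
Let $d$ be sufficiently large, and then let $n$ be sufficiently large. Every solution on $\Sn$ with $\nu>2dN+2^{n/4}$ satisfies $\cE\ge\cE_*$.
\end{thm}

Suppose that, for a fixed large $d$ and a sequence $n\to\infty$, there are solutions $\psi$ with $\nu>2dN+2^{n/4}$ and $\cE<\cE_*$. We may assume that they are centered, so Corollary~\ref{cround} applies. The subspace $P$ will be chosen later. Put
\begin{gather*}
\delta=U-U_*,\qquad f=2(\sqrt\rho-\sqrt{\rho_*}),\qquad\cQ(\xi)=2((D-V)\xi,\xi),\\
\cR(\eta)=2((\cN-1)\eta,\eta)-\int\big(U_*|\eta|^2+\delta\,|\psi_*+\eta|^2\big).
\end{gather*}
Here $\psi_*=X_*\psi_0$ with any unit $\psi_0$; all estimates are uniform in $\psi_0$. Since $D\psi_*=V_*\psi_*$,
\begin{equation}\label{QR}
\cQ(\psi_*+\eta)=\cR(\eta)\qquad\text{for }\eta\in E^+.
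\end{equation}
For small $\tau>0$, let $G=\{|\rho/\rho_*-1|\le\tau,\ \tau\le\rho_*\le1/\tau\}$, and let $S$ be its complement.

\begin{lem}\label{local}
Let $n$ be large in terms of $\tau$. With $F=C\tau+C\,1_S(1+U_++U_{*+})$, we have for all $\eta$
\begin{gather*}
\cR(\eta)\ge\cE_*-\cE+\cB(\eta)-\int(1_GU_*+F)|\eta|^2,\qquad\text{where}\\
\cB(\eta)=2((\cN-1)\eta,\eta)+\big(\tfrac12-C\tau\big)\int_Gf^2+c\int_Sf^2-2\int_Gf\ip\eta{\hat\psi_*}.
\end{gather*}
If $\tau$ is less than an absolute constant, $|S|\le\ep_d$ and $\eta_{\le1}=0$, then
\begin{equation}\label{coer}
\cB(\eta)\ge c\big(\|f\|^2+\nn\eta^2\big).
\end{equation}
\end{lem}

\begin{proof}
We estimate $\Upsilon=U_*|\eta|^2+\delta|\psi_*+\eta|^2-(\rho-\rho_*)$ pointwise. Put $t=V/V_*$, so that $\delta=n\rho_*^{1/n}(t-1)$ and
$$\Theta:=\rho-\rho_*-r\delta=\rho_*\big(t^n-1-n(t-1)\big)\ge\tfrac14f^2.$$
Then $\Upsilon=U|\eta|^2+2\delta\ip\eta{\psi_*}-\Theta$.

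On $G$ we have $|\delta|\le C\tau$, $\sqrt r\,\delta=(1+O(\tau))f$ and $\Theta=(\frac12+O(\tau))f^2$. So
$$\Upsilon\le(U_*+C\tau)|\eta|^2+2f\ip\eta{\hat\psi_*}-\big(\tfrac12-C\tau\big)f^2.$$
If $\delta\ge0$, Taylor's formula gives $r\delta^2\le4\rho_*^{1/n}\Theta$, so $\Upsilon\le-\frac12\Theta+(U_++C\rho_*^{1/n})|\eta|^2$. If $\delta<0$, put $t'=\min(n(1-t),2)$. Then $t'-1+t^n\ge ct'^2$ and $f^2\le C\rho_*t'^2$. Hence
\begin{align*}
\Upsilon&\le U_*|\eta|^2-t'\rho_*^{1/n}\big(r-2\sqrt r\,|\eta|\big)+\rho_*(1-t^n)\\
&\le-cf^2+(U_{*+}+C\rho_*^{1/n})|\eta|^2.
\end{align*}
We use these two bounds on $S$. Since $\rho_*^{1/n}\le2+U_{*+}$, integration gives the first assertion.

Now let $\eta_{\le1}=0$. We have
$$2\Big|\int_Gf\ip{\eta_{\ge3}}{\hat\psi_*}\Big|\le\tfrac13\int_Gf^2+3\|\eta_{\ge3}\|^2,$$
and $2(k-1)-3\ge\frac14(k+1)$ for $k\ge3$. So it remains to show that $|\int_Gf\ip{\eta_2}{\hat\psi_*}|\le\ep_d\|f\|\|\eta_2\|$.

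Let $e_1,\dots,e_d$ be an orthonormal basis of $P$ and put $q_i=\ip{\eta_2}{e_i\psi_0}$, so that $\sum\|q_i\|^2\le\|\eta_2\|^2$. By Lemma~\ref{starround} and \eqref{hyper}, $\ip{\eta_2}{\hat\psi_*}$ is within $\ep_d\|\eta_2\|$ of $\sqrt{n/d}\sum x_iq_i$ in $L^2$. For $h\in\cH_3$, summation over all $n+1$ coordinates gives $\sum\|(x_ih)_2\|^2=\frac3{n+5}\|h\|^2$. By duality, the component of degree $3$ of $\sqrt{n/d}\sum x_iq_i$ has norm at most $\sqrt{3/d}\,\|\eta_2\|$. The rest is a linear function $\ell$ with $\|\ell\|\le C\|\eta_2\|$. By \eqref{center}, $\int f\ell=0$. Therefore $|\int_Gf\ell|\le C|S|^{1/4}\|f\|\|\eta_2\|$.
\end{proof}

Next we compare $\cQ$ with the Hessian. We have $2((D-A)\xi,\xi)=\cQ(\xi)-\pi(\xi)$, where
$$\pi(\xi)=\int\Omega\,\ip\xi{\hat\psi}^2,\qquad\Omega=\frac{4V}{n-1}\le3+\frac3nU_+.$$

\begin{lem}\label{trace}
There are real subspaces $\Sigma''\subset\Sigma'$ and $H'\subset H^{1/2}$, each of codimension at most $\frac122^{n/4}$, such that
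$$\pi(X_*\psi_0)\le C2^{-n/4}|\psi_0|^2\quad(\psi_0\in\Sigma''),\qquad\pi(\eta)\le o(1)\nn\eta^2\quad(\eta\in H').$$
\end{lem}

\begin{proof}
The form $\psi_0\mapsto\pi(X_*\psi_0)$ is non-negative with real trace $\int\Omega r\le C$. Discard its largest eigenvalues. Let $k=[\sqrt n]$. By the addition theorem, the trace of $\pi$ on $\cH_{\le k}\otimes\Sigma$ is $\dim\cH_{\le k}\int\Omega=e^{o(n)}$, and we do the same. Finally, $\pi(\eta_{>k})\le(3/k+C/n)\nn\eta^2$ by \eqref{Usmall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{threshold}]
We proceed in four steps.

\step{Step 1. For a suitable $P$ we have $\|f\|\to0$.}
Let $H(\xi)=2((\cN-1)\xi,\xi)-\int U|\xi|^2$. This form agrees with $\cQ$ on $E^+$. By \eqref{neg} and Lemma~\ref{trace}, $H\le o(1)\nn\cdot^2$ on $\Pi_+L\cap H'$, which has real dimension greater than $2dN$. But $H$ is the direct sum of $2N$ copies of the same form on real functions. So the scalar form satisfies $H\le o(1)\nn\cdot^2$ on a space of dimension $d+1$, and hence on a $d$-dimensional space of functions $\phi$ with mean zero. On that space, \eqref{Usmall} gives $\nn\phi\le C\|\phi_1\|$. Thus the linear parts define a $d$-plane $P$, and there are functions $\phi^1,\dots,\phi^d$ with
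$$\phi^i_{\le1}=\sqrt n\,x_i,\qquad\nn{\phi^i}\le C,\qquad H(\phi^i)\le o(1),$$
where $x_1,\dots,x_d$ are the coordinates of $P$. We use this $P$ to define $\psi_*$.

Put $\mathfrak e=(2\cN-2-U_*)\psi_*$. We claim that $\|\mathfrak e\|\to0$. Indeed, $\mathfrak e=2(\cN-\Gamma)\psi_*$ and $2(\Gamma-1)\psi_*=U_*\psi_*$. Comparing eigenvalues gives $\|\mathfrak e\|\le2\|\Pi_-(U_*\psi_*)\|$. By Lemma~\ref{limit}, $U_*\psi_*$ is for large $n$ as close as we like in $L^2$ to $\chi=h(s)y\psi_0$, with a fixed $h\in C_c^\infty(0,\infty)$. By \eqref{sep}, $\|\Pi_-\chi\|\le\frac1n\|\Gamma\chi\|=O(n^{-1/2})$. This proves the claim, and shows that $\nn{\psi_*}$ is bounded.

Since $\|b\|\to0$, the part of $\psi_*$ of degree at most one is $(\kappa\sqrt n\,x_P+o(1)x_Q)\psi_0$, with $\kappa$ bounded. Put $\xi=\kappa\sum\phi^ie_i\psi_0$ and $\eta=\xi-\psi_*$. Then $\nn\eta$ is bounded, $\|\eta_{\le1}\|\to0$, and
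$$o(1)\ge\kappa^2\sum H(\phi^i)=H(\xi)=\cR(\eta)+(\mathfrak e,\psi_*+2\eta).$$
Fix a small absolute $\tau$. Then $|S|\le\ep_d$. Lemmas~\ref{local} and~\ref{small} give $\cR(\eta)\ge c\|f\|^2-o(1)$. Hence $\|f\|\to0$.

\step{Step 2. Adjustment of $P$.}
The matrix $n\int\rho_*\,x\otimes x$ is scalar on $P$ and on $Q$. The two eigenvalues tend to $\frac1d\int s^2\Phi^2$ and $\int\Phi^2$, and the first limit is larger by \eqref{hardy}. By Step 1, the matrix $n\int\rho\,x\otimes x$ differs from it by $o(1)$ in operator norm. So its top $d$ eigenvectors span a plane at distance $o(1)$ from $P$. We replace $P$ by this plane. By Lemma~\ref{limit}, we still have $\|f\|\to0$.

Now $\int(\rho-\rho_*)\,\mathfrak q=0$ for every quadratic form $\mathfrak q$ that is bilinear in $x_P$ and $x_Q$. Since $\rho-\rho_*=\frac12f(\sqrt\rho+\sqrt{\rho_*})$ and $\|\sqrt\rho+\sqrt{\rho_*}-2e\|_4\le\ep_d$, inequality \eqref{hyper} gives $|\int f\mathfrak q|\le\ep_d\|f\|\|\mathfrak q\|$. From now on we let $\tau\to0$ so slowly that Lemma~\ref{local} applies and $|S|\to0$. This is possible since $\Phi\neq0$ almost everywhere. Then also
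\begin{equation}\label{gauge}
\Big|\int_Gf\mathfrak q\Big|\le\ep_d\|f\|\|\mathfrak q\|.
\end{equation}

\step{Step 3. Positivity on a subspace.}
Let $Y_0$ be the space of $\eta\in E^+$ such that $\eta_0=0$ and $\eta_1$ depends only on $x_Q$. Its complex codimension in $E^+$ is $N+nN-(m-1)N=(d+1)N$. We claim that
\begin{equation}\label{pos}
\cQ(X_*\psi_0+\eta)\ge\big(\cE_*-\cE+c\|f\|^2\big)|\psi_0|^2+c_d\nn\eta^2\qquad(\psi_0\in\Sigma',\ \eta\in Y_0).
\end{equation}
By homogeneity and continuity we may assume $|\psi_0|=1$, and use \eqref{QR}. Put $U^\flat=\max(U_*,-2\log d)$. Then $1_GU_*\le U^\flat+2\log d\cdot1_S$. By Lemma~\ref{small}, we may replace $1_GU_*+F$ by $U^\flat$ in Lemma~\ref{local}, with an error $o(1)\nn\eta^2$.

Write $\eta=\eta'+\eta''$, where $\eta'$ is the orthogonal projection onto the functions $\sum x_\alpha F_\alpha(\theta)$, with $x_\alpha$ the coordinates of $Q$. This projection commutes with $\cN$ and $U^\flat$. We have $\eta'=\eta_1+\eta'_{\ge3}$ and $\eta''_{\le1}=0$. By \eqref{coer} and \eqref{Usmall},
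\begin{multline}\label{split}
\cR(\eta)\ge\cE_*-\cE+c\big(\|f\|^2+\nn{\eta''}^2\big)+k(\eta')\\-2\int_Gf\ip{\eta'}{\hat\psi_*}-o(1)\nn\eta^2,
\end{multline}
where $k(\eta')=((2\cN-2-U^\flat)\eta',\eta')$.

To estimate $k$, regard $F_\alpha(\theta)$ as a function on the sphere $\mathbb S^{n+2}\subset\R^d\times\R^{m+2}$. The map $x_\alpha F\mapsto F$ is a multiple of an isometry, and it lowers the degree of a spherical harmonic by one. So it turns $k$ into the form $2\cN-U^\flat$ on $\mathbb S^{n+2}$. The law of $\theta$ on $\mathbb S^{n+2}$ has density $\frac{n+1}m\cos^2\theta$ with respect to its law on $\Sn$. By Lemmas~\ref{limit} and~\ref{starround} and \eqref{Estar},
$$\lim\int_{\mathbb S^{n+2}}\Big(1+\frac{U^\flat}{n+1}\Big)^{n+2}=\int\max(e^{-2}\Phi^2,d^{-2})\le e^{-\frac1{2d}}+d^{-2}<e^{-\frac1{3d}}.$$
H\"older's inequality and \eqref{beck} on $\mathbb S^{n+2}$ now give $k(\eta')\ge\frac1{4d}\|\eta'\|^2$. On the other hand, \eqref{Usmall} gives $k(\eta')\ge\nn{\eta'_{\ge3}}^2-\ep_d\nn{\eta'}^2$. Together these yield
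\begin{equation}\label{kbounds}
\|\eta_1\|^2\le4d\,k(\eta'),\qquad\nn{\eta'_{\ge3}}^2\le\ep_d\,d\,k(\eta').
\end{equation}

It remains to bound the mixed term in \eqref{split}. By Lemmas~\ref{starround} and~\ref{small}, we may replace $\hat\psi_*$ by $\varsigma y\psi_0$, with an error $o(1)\|f\|\nn{\eta'}$. For $v\in\Sigma$, the mean of $\ip v{y\psi_0}^2$ over $y$ is at most $|v|^2/d$, and $\eta'$ does not depend on $y$. So $\|\ip{\eta'_{\ge3}}{y\psi_0}\|\le d^{-1/2}\|\eta'_{\ge3}\|$. In the same way, by Lemma~\ref{starround} and \eqref{hyper}, the function $\mathfrak q=\ip{\eta_1}{\sqrt{n/d}\,x_P\psi_0}$ satisfies
$$\|\mathfrak q\|\le Cd^{-1/2}\|\eta_1\|,\qquad\|\ip{\eta_1}{\varsigma y\psi_0}-\mathfrak q\|\le\ep_d\,d^{-1/2}\|\eta_1\|.$$
By \eqref{gauge} and \eqref{kbounds}, the mixed term is at most $\ep_d\|f\|\,k(\eta')^{1/2}$ in absolute value. Inserting this in \eqref{split} proves \eqref{pos}.

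\step{Step 4. Conclusion.}
By \eqref{pos}, $\cQ$ is positive definite on $Y=B\oplus Y_0$. It is negative definite on $E^-$. So $Y\oplus E^-$ is a direct sum, of complex codimension $dN$ in $H^{1/2}$.

Suppose first that $\|f\|\ge n^{-9}$. The space $Y\cap(L+E^-)$ has real dimension at least $\nu-2dN>2^{n/4}$. So it contains a non-zero $\xi=X_*\psi_0+\eta$ with $\psi_0\in\Sigma''$ and $\eta\in H'$. By \eqref{pos} and Lemma~\ref{trace}, $\cQ(\xi)>\pi(\xi)$. This contradicts \eqref{neg}.

Suppose next that $\|f\|<n^{-9}$. From $|t-1|\le|t^{n/2}-1|$ we get $r\delta^2\le n^2\rho_*^{1/n}f^2$. Since $\|f\|_8\le C$, we have $\|f\|_4\le C\|f\|^{1/3}\le Cn^{-3}$. Also, $n^{-1}\cot^2\theta$ is bounded in $L^4$. The pointwise bound in Lemma~\ref{below} therefore gives $\|\delta\xi\|\le C_d\,n^{-2}\|\xi\|$ for $\xi\in Z$. By Corollary~\ref{inertia}, $\cQ$ is negative definite on $Z\oplus E^-$. As $\dim Z=dN$, this space is a complement of $Y$. So $\cQ$ is non-degenerate. This contradicts $(D-V)\psi=0$.
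\end{proof}

\subsection{The upper bound on $M$}

\begin{thm}\label{test}
Let $d$ and $n$ be as in Theorem~\ref{threshold}. If $(M,g)$ is not locally conformally flat and $j\le dN+N/(4n^4)$, then
$$\Lambda_j(M,[g],\sigma)<\cE_*^{1/n}\Lambda_1(\Sn).$$
\end{thm}

\begin{proof}
Choose a point where the Weyl tensor does not vanish, and change $g$ conformally so that the Ricci tensor vanishes there. Choose normal coordinates in which the curvature tensor at this point is the tensor $R$ of Proposition~\ref{weyl}. We use the Bourguignon--Gauduchon trivialization and rescale the metric to $g_\ep=\ep^{-2}g$. By \cite[Sections 3 and 4]{AGHM}, on a ball $|\mathrm x|\le c/\ep$,
\begin{gather*}
D_{g_\ep}\varphi=D\varphi+\ep^2h_{ij}\,\partial_i\cdot\partial_j\varphi+O\big(\ep^3|\mathrm x|^3|\nabla\varphi|+\ep^3|\mathrm x|^2|\varphi|\big),\\
dv_{g_\ep}=\big(1+O(\ep^3|\mathrm x|^3)\big)d\mathrm x.
\end{gather*}
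Here $D$ is the Euclidean operator, and constants may now depend on $n$ and $M$.

Transfer $V_*$ and its eigenspinors to $\R^n$. The potential becomes a function $V\asymp(1+|\mathrm x|)^{-2}$. The eigenspinors are $O(|\mathrm x|^{1-n})$ and their gradients are $O(|\mathrm x|^{-n})$. By \eqref{count}, there is a space $Y_1$ of dimension $dN$ spanned by eigenspinors with eigenvalues in $(0,1)$. Let $Y_2\subset B$ be the subspace given by Proposition~\ref{weyl}.

For $\varphi=\varphi_1+\varphi_2\in Y_1\oplus Y_2$ put $\tilde\varphi=\chi(\ep\mathrm x)\varphi$, where $\chi$ is a fixed cut-off function equal to $1$ near $0$. Then $D_{g_\ep}\tilde\varphi=\chi D\varphi+E$, with $|E|\le C\ep^2(1+|\mathrm x|)^{2-n}\|\varphi\|$. The tensor $h$ is trace-free, so
$$\int\ip E{\varphi_2}=\ep^2\cW_R(\varphi_2)+O\big(\ep^2\|\varphi_1\|\|\varphi\|+\ep^3\|\varphi\|^2\big).$$
Since $\la^2-\la<0$ on $(0,1)$, expanding the square gives
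\begin{multline*}
\int_MV^{-1}|D_{g_\ep}\tilde\varphi|^2-\int_M\ip{D_{g_\ep}\tilde\varphi}{\tilde\varphi}\\\le-c\|\varphi_1\|^2+\ep^2\cW_R(\varphi_2)+C\ep^2\|\varphi_1\|\|\varphi\|+C\ep^3\|\varphi\|^2\le-c\,\ep^2\|\varphi\|^2
\end{multline*}
for small $\ep$.

Extend $V$ from the support of $\chi(\ep\,\cdot)$ to a smooth positive function on $M$ with $\int_MV^ndv_{g_\ep}\le(1+C\ep^3)\,\cE_*\Lambda_1(\Sn)^n$. In the metric $V^2g_\ep$, the spinors corresponding to the $\tilde\varphi$ satisfy $0<\|D\tilde\varphi\|^2\le(1-c\ep^2)(D\tilde\varphi,\tilde\varphi)$. The min-max principle for $D^{-1}$, applied to the space of all $D\tilde\varphi$, gives $\la_j^+(V^2g_\ep)\le1-c\ep^2$. This proves the theorem.
\end{proof}

\section{Proofs of Theorems~\ref{main1} and~\ref{main2}}\label{sec5}

The link between eigenvalues and solutions is the following statement, which holds in every dimension $n\geq3$.

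\begin{prop}\label{minmax}
Let $(M,g,\sigma)$ have volume one and let $\Lambda=\la_j^+(g)$. There are a solution $\psi^0$ of \eqref{SY} on $M$, possibly zero, and finitely many non-zero solutions $\psi^1,\psi^2,\dots$ on $\Sn$ such that
$$\sum_{l\ge0}\cE(\psi^l)\le\Big(\frac\Lambda{\Lambda_1(\Sn)}\Big)^n,\qquad\sum_{l\ge0}\nu(\psi^l)\ge2j.$$
\end{prop}

\begin{proof}
\step{Subcritical solutions.}
Fix $2<t<p$. For $\ell\ge\Lambda$, let $E_\ell$ be the sum of the eigenspaces of $D$ with $|\la|\le\ell$, and let $\Pi_\ell$ be the projection onto it. Let $k$ be the real dimension of its non-positive part. Consider the $C^2$ function $R(\psi)=(D\psi,\psi)/\|\psi\|_t^2$ on the real projective space of $E_\ell$.

For small $a>0$, the set $\{R\le a\}$ misses the projective space of the positive part. It therefore lies in a set that retracts onto $\R P^{k-1}$. The set $\{R\le\Lambda\}$ contains a linear $\R P^{k+2j-1}$. So the restriction map from $\{R\le\Lambda\}$ to $\{R\le a\}$ is not injective on $H^{k+2j-1}(\,\cdot\,;\mathbb Z_2)$. The same holds, with slightly changed levels, for Morse functions that are $C^2$-close to $R$. These must have a critical point of index at least $k+2j-1$ between the two levels. In the limit we obtain a critical point $\psi$ of $R$ with $a/2\le R(\psi)\le\Lambda$, at which the Hessian is non-positive on a subspace of dimension $k+2j-1$.

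Scale $\psi$ so that $D\psi=\Pi_\ell(|\psi|^{t-2}\psi)$; then $\|\psi\|_t^{t-2}\le\Lambda$. Put
$$A\xi=|\psi|^{t-2}\big(\xi+(t-2)\ip\xi{\hat\psi}\hat\psi\big).$$
Adding the direction $\psi$, we see that $D-A\le0$ on a subspace of $E_\ell$ of dimension $k+2j$. Put $A'=A+1/\ell$. The problem $D\xi=\la\Pi_\ell A'\xi$ on $E_\ell$ has exactly $k$ non-positive eigenvalues. Hence it has at least $2j$ eigenvalues in $(0,1]$, and $A'^{1/2}\Pi_\ell D^{-1}A'^{1/2}$ has at least $2j$ eigenvalues $\ge1$.

Let $\ell\to\infty$. The critical points are bounded in $H^{1/2}$. As $t<p$, a subsequence converges in $H^{1/2}$, and the operators converge in norm. We obtain $\psi_t$ with
$$D\psi_t=|\psi_t|^{t-2}\psi_t,\qquad\big\||\psi_t|^{t-2}\big\|_n\le\|\psi_t\|_t^{t-2}\le\Lambda,$$
such that $K_{A_t}$ has at least $2j$ eigenvalues $\ge1$. Thus there are spinors $\xi_t^1,\dots,\xi_t^{2j}$, bounded in $H^{1/2}$, with
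$$\xi_t^a=\la_t^aD^{-1}A_t\xi_t^a,\qquad(A_t\xi_t^a,\xi_t^b)=\delta_{ab},\qquad c\le\la_t^a\le1.$$

\step{The critical limit.}
Let $t\to p$ along a sequence with $\la_t^a\to\la^a$. Apply G\'erard's profile decomposition \cite{Ge}, in local trivializations, to the tuple $\Xi_t=(\xi_t^a)_a$. It provides asymptotically orthogonal sequences of points and scales $(x_t^l,\ep_t^l)$, $l\ge1$, with $\ep_t^l\to0$. It also provides the weak limit $\Xi^0$ on $M$ and the weak limits $\Xi^l\in\dot H^{1/2}(\R^n)$ of the rescaled sequences. The difference between $\Xi_t$ and the sum of the first $l$ rescaled profiles tends to zero in $L^p$, as first $t\to p$ and then $l\to\infty$.

In the $l$-th frame, put $\tilde\psi_t=(\ep_t^l)^{1/(t-2)}\psi_t(x_t^l+\ep_t^l\,\cdot)$. It solves the same equation for the rescaled metric. It is bounded in $L^t$ because $t/(t-2)>n$, and hence it is bounded in $W^{1,q}_{\rm loc}$. So a subsequence converges almost everywhere to a solution $\psi^l\in L^p(\R^n)$ of \eqref{SY}. The rescaled $A_t$ converge almost everywhere, and weakly in $L^n$, to its linearization $A^l$. In the same way $\psi_t$ converges on $M$ to a solution $\psi^0$.

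Fatou's lemma and the orthogonality of the frames give $\sum_l\int|\psi^l|^p\le\Lambda^n$. For $l\ge1$, $\psi^l$ defines a solution on $\Sn$, since a point singularity of an $L^p$ solution is removable. Only finitely many of these are non-zero, because each has energy at least $1$.

The profiles satisfy $\xi^{a,l}=\la^aD^{-1}A^l\xi^{a,l}$, on $M$ for $l=0$ and on $\Sn$ for $l\geq1$. Here we use that the projection of $A_t\xi_t^a$ onto $\ker D$ is bounded in $C^0$, so that it disappears after rescaling. Insert the decomposition into $(A_t\xi_t^a,\xi_t^b)=\delta_{ab}$. The remainder is negligible by H\"older's inequality, and products of different profiles tend to zero in $L^{p/2}$. We obtain
$$\sum_l(A^l\xi^{a,l},\xi^{b,l})=\delta_{ab}.$$
So $\bigoplus_lK_{A^l}$ has $2j$ orthonormal eigenvectors with eigenvalues $1/\la^a\ge1$.
\end{proof}

Fix $d$ and $n$ so large that Theorem~\ref{threshold} holds and that $\ep_d<1$ in Corollary~\ref{cround} for $k=1$. We first note that no finite family of non-zero solutions on $\Sn$ satisfies
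\begin{equation}\label{family}
\sum_l\cE(\psi^l)<\cE_*\qquad\text{and}\qquad\sum_l\nu(\psi^l)>2dN+2^{n/4}.
\end{equation}
Indeed, each member has energy at least $1$ and $\cE_*<e^2$, so there are at most seven members. One of them has index at least $dN/4$. By Corollary~\ref{cround} its energy exceeds $e^2-1$, so it is the only member. This contradicts Theorem~\ref{threshold}.

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $dN+2^{n/4}<j\le(d+1)N$. By \eqref{count} and the existence of $B$, the metric $V_*^2g_{\Sn}$ has $\la_j^+\le1$. So $\Lambda_j(\Sn)\le\cE_*^{1/n}\Lambda_1(\Sn)$. If this inequality were strict, Proposition~\ref{minmax} with $M=\Sn$ would give a family satisfying \eqref{family}. Hence equality holds, and $V_*^2g_{\Sn}$ is a minimizer. It is not round, because a round metric gives the value $(1+2/n)\Lambda_1(\Sn)$, which is larger by \eqref{Estar}. This proves (1). Part (2) is now Theorem~\ref{test}.
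\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
For large $n$ there is an integer $j$ with $dN+2^{n/4}<j\le dN+N/(4n^4)$. By Theorem~\ref{test}, some conformal metric of volume one has $\la_j^+<\cE_*^{1/n}\Lambda_1(\Sn)$. Apply Proposition~\ref{minmax} to this metric. If $\psi^0$ were zero, the remaining solutions would satisfy \eqref{family}. Therefore $\psi^0\ne0$, and $\cE(\psi^0)<\cE_*<e^2$. By conformal covariance this gives the required solution for $g$. Reversing the sign of Clifford multiplication replaces $D$ by $-D$ and affects none of the arguments.
\end{proof}

\end{document}
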